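\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\D}{\mathcal D}\newcommand{\Per}{\mathcal P}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\GSO}{\mathrm{GSO}}\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\HSpin}{\mathrm{HSpin}}
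\newcommand{\std}{\mathrm{std}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Ad}{\mathrm{Ad}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Non-polarised hyperspherical periods]{Periods of non-polarised strongly tempered hyperspherical varieties and central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Relative Langlands duality predicts that the period of a strongly tempered hyperspherical variety computes a central $L$-value. We consider all such varieties whose dual symplectic representation is irreducible. Over any number field, we prove that a nonzero period of a tempered cusp form in the generic spectrum forces a nonzero central value, apart from two endoscopic situations in which the $L$-function becomes polarised. This includes the spinor $L$-function of $\GSp_{12}$, of degree $64$. The proof rests on a general theorem: if the moment map of a Hamiltonian variety misses the regular elements, then the period of its fixed-point variety on a Levi subgroup detects a pole of an Eisenstein series.
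\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Relative Langlands duality and central $L$-values}
Let $\rho$ be a symplectic representation of a dual group $G^\vee$ which is multiplicity free and anomaly-free, with connected generic stabiliser. The duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} should attach to $\rho$ a strongly tempered hyperspherical $G$-variety. Mao, Wan and Zhang \cite{MWZ} wrote down the corresponding quadruples $\D$, starting from the tables of Knop \cite{Kn}. For a tempered cuspidal representation $\pi$ and $\varphi\in\pi$, one expects
\begin{equation}\label{conj}
\frac{|\Per_\D(\varphi)|^2}{\langle\varphi,\varphi\rangle}\ \sim\ \frac{L(1/2,\pi,\rho)}{L(1,\pi,\Ad)}
\end{equation}
up to constants and finitely many local factors.

When $\rho=\tau\oplus\tau^\vee$ is polarised, the period is a Rankin--Selberg integral for $L(s,\pi,\tau)$. The integrals that were missing from this part of the list were recently unfolded by Loh \cite{Loh}. At the other extreme are the irreducible $\rho$. Here the period should be a square root of the $L$-value, and there is no complex parameter in which to unfold it. The first consequence of \eqref{conj} to be established is then the implication
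\begin{equation}\label{imp}
\Per_\D|_\pi\neq0\quad\Longrightarrow\quad L(1/2,\pi,\rho)\neq0 .
\end{equation}

\subsubsection{Period invariant}
Let $k$ be a number field with adeles $\A$, and write $[G]=G(k)\backslash G(\A)$. By a \emph{quadruple} $\D=(G,H,\rho_H,\iota)$ we mean a split connected semisimple group $G$, a homomorphism $\iota:\SL_2\to G$, a split connected reductive group $H$ mapping with finite kernel to the centraliser $Z_G(\iota)$, and a symplectic representation $(\rho_H,S)$ of $H$. We do not require $\D$ to be hyperspherical. Let $\g=\bigoplus\g_i$ be the grading defined by $\iota$, and put
\[
U=\exp(\g_{\geq1}),\qquad R=H\ltimes U,\qquad \W=S\oplus\g_1 .
\]
We always assume that the Weil representation $\omega$ of $\W$ admits the standard splitting of \S\ref{s:weil}. Then $R(\A)$ acts on $\omega$, each $\Phi\in\omega$ gives a theta series $\Theta^\Phi$ on $[R]$, and the period is
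\begin{equation}\label{period}
\Per_\D(\varphi,\Phi)=\int_{[R]}\varphi(r)\Theta^\Phi(r)\,dr .
\end{equation}
If $\W=0$, then $\Theta^\Phi$ is a character $\psi_U$ of $[U]$.

\subsection{Main results}
Table~\ref{T1} lists, up to isogeny, the strongly tempered quadruples of \cite{MWZ} with irreducible $\rho$. They come from \cite[Table 1]{Kn} after removing the anomalous representations and the symmetric cube of $\SL_2$, whose generic stabiliser is disconnected.

\begin{table}[h]
\caption{Strongly tempered quadruples with irreducible $\rho$.}\label{T1}
\small
\begin{tabular}{llllll}\hline
Row&$(G^\vee,\rho)$&$G$&$H$&$\rho_H$&$\iota$\\\hline
1&$(\Sp_{2m}\times\SO_{2l},\std\otimes\std)$&$\SO_{2m+1}\times\SO_{2l}$&\multicolumn{3}{l}{the Bessel model}\\
2, $m=1$&$(\Spin_7\times\Sp_{2m},\Spin\otimes\std)$&$\PGSp_6\times\SO_{2m+1}$&$\PGL_2$&$0$&$([3^2],1)$\\
2, $m=2$&&&$\Sp_4\cdot\SL_2$&$0$&$1$\\
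2, $m=3$&&&$\Sp_6\cdot\Spin_7$&$6\otimes8$&$1$\\
2, $m\geq4$&&&$\Sp_6\cdot\Spin_8$&$6\otimes8$&$(1,[2m-7,1^8])$\\
3&$(\Spin_9\times\SL_2,\Spin\otimes\std)$&$\PGSp_8\times\PGL_2$&$\SL_2\cdot\SL_2$&$0$&$([3^2,1^2],1)$\\
4&$(\Spin_{11},\Spin)$&$\PGSp_{10}$&$\PGL_2$&$0$&$[5^2]$\\
5&$(\Spin_{13},\Spin)$&$\PGSp_{12}$&$\PGSp_4$&$0$&$[3^4]$\\
6&$(\SL_6,\wedge^3)$&$\PGL_6$&$\PGL_2$&$0$&$[3^2]$\\
7&$(\Spin_{12},\HSpin)$&$\PGSO_{12}$&$\PGL_2$&$0$&$[6^2]$\\
8&$(E_7^{\rm sc},56)$&$E_7^{\rm ad}$&$\PGL_2$&$0$&$E_6$\\\hline
\end{tabular}
\end{table}

In every row $\iota$ is principal in a standard Levi subgroup. In rows 4--8 we have $H=Z_G(\iota)^\circ$. The maps $H\to G$ in rows 2 and 3 are given in \S\ref{s:transfer} and \S\ref{s:proof}. In row 7, $\rho$ is attached to the node which lies outside the Levi subgroup of type $A_5$ containing $\iota$.

The \emph{generic spectrum} is the orthogonal complement, in the space of cusp forms, of the forms whose Whittaker function is identically zero. It is multiplicity free, and every globally generic cuspidal representation has a realisation in it. We write $L^\Sigma$ for a partial $L$-function, where $\Sigma$ is a large finite set of places.

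\begin{thm}\label{main}
Let $(\D,\rho)$ be a row of Table~\ref{T1}, and let $\pi$ be an irreducible cuspidal representation of $G(\A)$ which is tempered at every place. In rows 2--5, assume that the component $\pi_1$ of $\pi$ on the first factor $\PGSp_{2n}$ lies in the generic spectrum. If $n=3$ or $5$, assume also that $L^\Sigma(s,\pi_1,\std)$ has no pole at $s=1$.

If $\Per_\D$ does not vanish on $\pi$, then $L^\Sigma(s,\pi,\rho)$ is holomorphic and nonzero at $s=1/2$.
\end{thm}

For example, row 5 says that for tempered $\pi$ in the generic spectrum of $\PGSp_{12}$,
\[
\int_{[\PGSp_4]}\int_{[U]}\varphi(uh)\psi_U(u)\,du\,dh\neq0\ \text{ for some }\varphi\in\pi\quad\Longrightarrow\quad L^\Sigma(1/2,\pi,\Spin_{13})\neq0 .
\]
Row 1 is a theorem of Jiang and Zhang \cite{JZ}, which we quote, and row 6 is due to Pollack, Wan and Zydor \cite{PWZ1}. In the excluded cases, $\pi_1$ is a lift from $\PGSO_6$ or $\PGSO_{10}$, and $\rho$ is polarised on the smaller dual group. We do not prove the converse of \eqref{imp} or the identity \eqref{conj}.

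Theorem~\ref{main} is deduced from a result valid for every split group. We call a quadruple \emph{irregular} if the image of its moment map contains no regular element (Definition~\ref{d:irr}). A cocharacter $\lambda$ of $H$ determines a parabolic subgroup $P=LN$ of $G$, a fixed-point quadruple $\D^\lambda$ for $L/\lambda(\Gm)$, and an explicit rational number $s_0$ (Definition~\ref{d:fix}).

\begin{thm}\label{pole}
Let $\D$ be an irregular quadruple, and let $\lambda$ be a nontrivial cocharacter of $H$ such that $L/\lambda(\Gm)$ and $H^\lambda/\lambda(\Gm)$ are semisimple. Let $\Pi$ be an irreducible cuspidal representation of $L/\lambda(\Gm)$ which is either globally generic or tempered at almost all places.

If $\Per_{\D^\lambda}$ does not vanish on $\Pi$, then $s_0>0$ and the Eisenstein series on $G$ induced from $\Pi$ has a pole at $s=s_0$.
\end{thm}

The proof requires no truncation and no description of $P\backslash G/R$. Irregularity shows that the theta series of $\D$ have no local Whittaker functionals, and the Casselman--Shalika formula then forces their $\Pi$-components to be residual. On the other hand, the period of a pseudo-Eisenstein series is a measure on $P(\A)\backslash G(\A)$. Different $R$-orbits therefore cannot cancel, and it is enough to compute one of them.

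\subsection{Organisation of paper}
Section~\ref{s:irr} introduces irregular and fixed-point quadruples and discusses earlier work. Section~\ref{s:prelim} collects what we need about Weil representations and Eisenstein series. Theorem~\ref{pole} is proved in Sections~\ref{s:theta} and~\ref{s:unfold}. In Section~\ref{s:lift} we transfer the periods on symplectic groups to orthogonal groups, and in Section~\ref{s:central} we prove Theorem~\ref{main}. The irregular quadruples used there are tabulated in Appendix~\ref{app}.

\section{Irregular Hamiltonian varieties}\label{s:irr}
In this section, we define the objects that appear in Theorem~\ref{pole} and give a criterion for irregularity.

\subsection{Irregular quadruples}
Let $(e,h,f)$ be the triple of $\iota$, and fix a nondegenerate invariant form $\kappa$ on $\g$. The form $\kappa(f,[x,y])$ makes $\g_1$ symplectic. Let $\mathcal H=\W\times\mathbb G_a$ be the Heisenberg group, and put $J=\Sp(\W)\ltimes\mathcal H$. We have a homomorphism $R\to J$, given on $U$ by $\exp(\sum x_i)\mapsto(x_1,\kappa(f,x_2))$.

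Let $z^*\in\mathrm{Lie}(J)^*$ be the central coordinate. Its coadjoint orbit is identified with $\W$ through the action of $\mathcal H$. Pulling back to $\mathfrak r=\mathrm{Lie}(R)$ gives a map $\mu:\W\to\mathfrak r^*$. The Hamiltonian variety of $\D$ is $G\times^R\mathcal Z$, where
\[
\mathcal Z=\{(w,\xi)\in\W\times\g^*\ :\ \xi|_{\mathfrak r}=\mu(w)\}.
\]

\begin{definition}\label{d:irr}
The quadruple $\D$ is \emph{irregular} if there is no geometric point $(w,\xi)$ of $\mathcal Z$ with $\xi$ regular.
\end{definition}

We attach to $\D$ the $H$-module $V_\D=S\oplus\g_1\oplus\g_0/\h$.

\begin{lem}\label{criterion}
If the stabiliser in $\h$ of a generic point of $V_\D$ is not abelian, then $\D$ is irregular.
\end{lem}
\begin{proof}
Identify $\g^*$ with $\g$. If $(w,\xi)\in\mathcal Z$, then $\xi\in f+\g_{\geq-1}$. By \cite[Lemma 2.1]{GG}, the action map $U\times(f+\g^e)\to f+\g_{\geq-1}$ is an isomorphism. For $\xi\in f+\g^e$, the condition $\xi|_{\mathfrak r}=\mu(w)$ says that $w\in S$ and prescribes $\xi|_\h$. As $\g^e\cong\g_0\oplus\g_1$, we obtain an $R$-equivariant isomorphism $\mathcal Z\cong R\times^HV_\D$. So $\xi$ has a nonabelian centraliser on a dense subset of $\mathcal Z$. Regular elements have abelian centralisers and form an open set \cite{Ko}, so none occurs.
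\end{proof}

\subsection{Fixed-point quadruples}
Let $\lambda:\Gm\to H$ be a cocharacter. A superscript $\lambda$ denotes fixed points. For an $H$-module $E$, we write $E^\pm$ for the parts of positive and negative $\lambda$-weight, and $d(E)$ for the sum of the positive weights, counted with multiplicity. Let $P=LN$ be the parabolic subgroup with $L=G^\lambda$ and $\mathrm{Lie}(N)=\g^+$. Under the hypothesis of Theorem~\ref{pole} it is maximal. We let $\varpi$ be its fundamental weight.

\begin{definition}\label{d:fix}
We put
\begin{equation}\label{s0}
\D^\lambda=\bigl(L/\lambda(\Gm),\ H^\lambda/\lambda(\Gm),\ S^\lambda,\ \iota\bigr),\qquad
s_0=\frac{d(\h)-d(V_\D)}{2\langle\varpi,\lambda\rangle}.
\end{equation}
\end{definition}

\begin{example}
Let $\D=(\PGL_{2n},\PGSp_{2n},0,1)$, with generic stabiliser $\mathfrak{sl}_2^{\,n}$, and let $\lambda(z)=\mathrm{diag}(zI_n,z^{-1}I_n)$. Then $d(\h)=n(n+1)$, $d(V_\D)=n(n-1)$ and $\langle\varpi,\lambda\rangle=n$, so $s_0=1$. The period of $\D^\lambda$ is the Petersson pairing. Theorem~\ref{pole} gives back the pole that produces the Speh representation.
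\end{example}

\subsection{The residue method}
The idea of relating a period on a Levi subgroup to a period of a residual Eisenstein series is due to Jacquet and Rallis \cite{JR}. It was developed by Jiang \cite{Ji}, by Ginzburg, Jiang and Rallis \cite{GJR} and by others. The closest work to ours is that of Pollack, Wan and Zydor. They treat row 6 in \cite{PWZ1}, using line (a) of our Table~\ref{T2}. In \cite{PWZ2} they treat six reductive spherical pairs, and they point out the role of non-tempered spherical varieties. These arguments evaluate a truncated period, and the unwanted terms are shown to vanish separately for each pair. Theorem~\ref{pole} replaces that step by one condition on the moment map. It also allows Fourier--Jacobi coefficients and theta series, as is needed for rows 3--5. The periods in row 2 with $m\leq2$, and in rows 4, 6, 7 and 8, are among those for which Wan and Zhang \cite{WZ} conjectured a precise form of \eqref{conj}.

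The use of disjointness from the Whittaker model to prove that periods vanish goes back to \cite{JR,AGR}. Moment map obstructions to distinction are studied by Gourevitch and Sayag \cite{GS}. Proposition~\ref{transfer} is a global instance of the descent of nilpotent orbits studied by Gomez and Zhu \cite{GZ} and by Gan and Wang \cite{GW}.

\section{Preliminaries}\label{s:prelim}
In this section, we fix the splitting of the metaplectic cover and recall the facts on Eisenstein series that we use.

\subsection{Notations and convergence}
Fix a nontrivial character $\psi$ of $k\backslash\A$. We choose a Borel subgroup $B_0=T_0N_0$ of $G$ for which $P$ is standard, and a good maximal compact subgroup $K\subset G(\A)$.

Each $\g_i$ is a self-dual $H$-module. Hence $R$ is unimodular and $G/R$ is quasi-affine. By \cite[Proposition A.1.1]{BP}, a rapidly decreasing function on $[G]$ restricts to a rapidly decreasing function on $[R]$. So \eqref{period} converges absolutely for such $\varphi$, and it is continuous in $\varphi$.

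\subsection{The Weil representation}\label{s:weil}
A change of splitting could twist our $L$-functions by a quadratic character, so we need to specify it. Suppose that a group preserves a polarisation $\W=Y\oplus Y'$. It then acts \emph{linearly} on the Schr\"odinger model $\mathcal S(Y')$, by
\[
\omega(a)\Phi(x)=|\det(a|Y)|^{1/2}\Phi(a^{-1}x).
\]
For a split torus this action does not depend on the stable polarisation. Indeed, partial Fourier transforms in weight coordinates reduce to the case where $Y$ contains all positive weight spaces for a fixed ordering.

A splitting of the metaplectic $\C^1$-cover over $H(\A)$ is \emph{standard} if a split maximal torus $T\subset H$ acts linearly. Let $H^{\rm sc}$ be the simply connected cover of the derived group. The group $H^{\rm sc}(k_v)$ is perfect, and
\begin{equation}\label{pres}
H(k_v)=\bigl(H^{\rm sc}(k_v)\rtimes T(k_v)\bigr)/T^{\rm sc}(k_v).
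\end{equation}
So a standard splitting is unique. It takes $H^{\rm sc}(k_v)$ into the double cover, and hence it is the canonical splitting on unipotent subgroups. It follows that $\Theta^\Phi$ is left $R(k)$-invariant.

\begin{lem}\label{split}
If no nonzero weight of $T$ on $\W$ is proportional to a root of $H$, then the standard splitting exists.
\end{lem}
\begin{proof}
Let $\alpha$ be a root. The corresponding $\SL_2$ acts trivially on the fixed space of $(\ker\alpha)^\circ$ in $\W$, and a generic cocharacter of this torus polarises the complement. So every root $\SL_2$ preserves a polarisation. A topological central extension of a split simply connected group over a local field splits if it splits over the long root subgroups $\SL_2$ \cite{Moo}. We thus get a unique splitting over $H^{\rm sc}(k_v)$. It is linear on each root $\SL_2(k_v)$, since that group is perfect, and hence on $T^{\rm sc}(k_v)$. By \eqref{pres}, it combines with the linear action of $T(k_v)$. At almost all places the integral points of $T$ and of the root subgroups fix the unramified vector, so the product over $v$ is defined.
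\end{proof}

The lemma applies to every quadruple in Tables~\ref{T1} and~\ref{T2}.

\subsection{Representations and Eisenstein series}
Let $P=LN$ and $\Pi$ be as in Theorem~\ref{pole}, and let $\chi$ be the cuspidal datum of $(L,\Pi)$. Put $t(g)=\langle\varpi,H_P(g)\rangle$, where $H_P$ is the Harish-Chandra map. Let $I(\Pi)$ be the space of $K$-finite vectors in the normalised induced representation, realised as functions on $N(\A)L(k)\backslash G(\A)$. For $\phi_0\in I(\Pi)$, let $E(s,\phi_0)$ be the Eisenstein series of $e^{st}\phi_0$.

Write $\bigoplus r_i$ for the representation of $L^\vee$ on $\mathrm{Lie}(N^\vee)$, graded by $\varpi$. If $\Pi_v$ is unramified with Satake parameter $c(\Pi_v)$, put
\[
p_v(X)=\prod_i\det\bigl(1-q_v^{-1}X^i\,r_i(c(\Pi_v))\bigr),\qquad\text{so that}\qquad p_v(q_v^{-s})=\prod_iL(1+is,\Pi_v,r_i)^{-1}.
\]
We use the following facts.
\begin{enumerate}
\item[(E1)] In $\Re s\geq0$, the poles of $E(s,\cdot)$ are those of the intertwining operator $M(s)$. They are simple, real and positive, and they occur only if $(P,\Pi)$ is self-associate. The residues, taken over all realisations of $\Pi$, span the discrete part of $L^2_\chi([G])$ \cite[IV.3.11, V.3.13]{MW}.
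\item[(E2)] There is a $G(\A)$-equivariant projection $F\mapsto F_\chi$ on the functions of uniform moderate growth on $[G]$. The function $F-F_\chi$ is orthogonal to the pseudo-Eisenstein series of $\chi$, and $F_\chi$ is orthogonal to those of all other data \cite[Theorem 2.9.4.1]{BCZ}.
\item[(E3)] On vectors unramified outside $\Sigma$,
\begin{equation}\label{M}
M(s)=\prod_i\frac{L^\Sigma(is,\Pi,r_i)}{L^\Sigma(1+is,\Pi,r_i)}\bigotimes_{v\in\Sigma}M_v(s).
\end{equation}
In particular the poles do not depend on the realisation of $\Pi$. If $\Pi$ is globally generic, the Whittaker coefficient of $E(s,\phi_0)$ is $\prod_iL^\Sigma(1+is,\Pi,r_i)^{-1}$ times the Jacquet integrals at the places of $\Sigma$. These are entire, and can be made nonzero at any given $s$ \cite{Sh}.
\end{enumerate}

Let $\mathcal V$ be the span of the functions $\phi=b(t)\phi_0$, with $b\in C_c^\infty(\R)$ and $\phi_0\in I(\Pi)$. Define an operator $\partial$ on $\mathcal V$ by $\partial(b(t)\phi_0)=b'(t)\phi_0$. The pseudo-Eisenstein series of $\phi$ is
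\[
\mathcal E_\phi(g)=\sum_{\gamma\in P(k)\backslash G(k)}\phi(\gamma g).
\]
It is rapidly decreasing, and so is the sum of the absolute values of its terms \cite[II.1.10]{MW}.

\section{Theta series of irregular quadruples}\label{s:theta}
In this section, $\D$ is irregular. We show that its period sees only the residual part of a pseudo-Eisenstein series.

\subsection{Absence of Whittaker functionals}
\begin{lem}\label{local}
Let $v$ be a finite place. No subquotient of the $G(k_v)$-module $(C_c^\infty(G(k_v))\otimes\omega_v)_{R(k_v)}$ has a nonzero Whittaker functional.
\end{lem}
\begin{proof}
We use the following result of Bernstein and Zelevinsky \cite[Theorems 6.9 and 6.15]{BZ}. For an algebraic action, if an equivariant $l$-sheaf carries a nonzero equivariant distribution, then so does its restriction to some orbit. All groups below are unimodular, so this gives a functional on a stalk which is equivariant for the stabiliser.

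Twisted Jacquet functors are exact, so suppose that the module itself has a Whittaker functional. Apply the result to the action of $R\times N_0$ on $G$. We obtain a maximal unipotent subgroup $N'\subset G$, a nondegenerate character $\eta$ of its Lie algebra $\mathfrak n'$, and a nonzero $(\exp\mathfrak a,\psi\circ\eta)$-equivariant functional on $\omega_v$, where $\mathfrak a=\mathfrak r\cap\mathfrak n'$.

The image of $\exp\mathfrak a$ in $J$ lies in $J'=Q\ltimes\mathcal H$ for some maximal unipotent subgroup $Q\subset\Sp(\W)$. Let $Y$ be a $Q$-stable Lagrangian, and put $J''=Q\ltimes(Y\times\mathbb G_a)$. Write $\mathfrak j'$ and $\mathfrak j''$ for the Lie algebras. As a representation of $J'(k_v)$, the Weil representation is compactly induced from the character $\psi\circ z^*$ of $J''(k_v)$. A second application of the result gives $x\in J'(k_v)$ such that $\eta$ agrees with $\Ad^*(x)z^*$ on the preimage of $\Ad(x)\mathfrak j''$ in $\mathfrak a$. So $\eta|_{\mathfrak a}$ is the pullback of an element of $\Ad^*(x)(z^*+\mathfrak j''^\perp)$.

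Now $\mathfrak j'/\mathfrak j''=\W/Y$ is dual to $Y$, and $\langle qy,y\rangle=0$ for $q\in\mathrm{Lie}(Q)$ and $y\in Y$. Hence $z^*+\mathfrak j''^\perp=\Ad^*(Y)z^*$ in $\mathfrak j'^*$. It follows that $\eta|_{\mathfrak a}=\mu(w)|_{\mathfrak a}$ for some $w\in\W$. The functionals $\eta$ on $\mathfrak n'$ and $\mu(w)$ on $\mathfrak r$ therefore have a common extension $\xi\in\g^*$. Every extension of a nondegenerate character is regular \cite{Ko}. This contradicts the irregularity of $\D$.
\end{proof}

\subsection{The spectrum of the theta series}
Let $\mathcal X$ be the set of poles $s>0$ of $E(s,\cdot)$ such that $p_v(q_v^s)=0$ for almost all $v$. It is finite, because the $p_v$ are nonzero polynomials of a fixed degree. Put $a(X)=\prod_{s\in\mathcal X}(X-s)$.

\begin{prop}\label{spectral}
For all $\phi\in\mathcal V$ and $\Phi\in\omega$, we have $\Per_\D(\mathcal E_{a(\partial)\phi},\Phi)=0$.
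\end{prop}
\begin{proof}
Let $\Psi\in C_c^\infty(G(\A))$ be bi-$K$-finite, and define $F$ by
\[
\overline{F(g)}=\int_{[R]}\sum_{\gamma\in G(k)}\Psi(r^{-1}\gamma g)\,\Theta^\Phi(r)\,dr .
\]
Then $F$ is $K$-finite and of uniform moderate growth. For rapidly decreasing $\varphi$ we have $\langle\varphi,F\rangle=\Per_\D(\Psi*\varphi,\Phi)$, where $\Psi*\varphi(x)=\int\Psi(g)\varphi(xg)\,dg$. The map $\Psi\otimes\Phi\mapsto\overline F$ factors through the $R(k_v)$-coinvariants. By Lemma~\ref{local} and (E2), the $G(k_v)$-module generated by $F_\chi$ has no Whittaker functional, for every finite $v$. We show in three steps that $F_\chi$ is residual.

\emph{Step 1: difference equations.} The cuspidal components of $F_\chi$ belong to $(P,\Pi)$ and to its associate. The associate satisfies the same hypothesis, so it is enough to discuss $(P,\Pi)$. By $K$-finiteness, the $\Pi$-part of the constant term along $P$ is a finite sum $\sum_jc_j(t)\phi_j$. Here $c_j\in C^\infty(\R)$, and the $\phi_j$ are linearly independent vectors in the representation induced from the $\Pi$-isotypic space. Choose $\Sigma$ so that, for $v\notin\Sigma$, all data are unramified and $\Pi_v$ is generic. We claim that
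\begin{equation}\label{diff}
p_v(\tau_v)c_j=0\quad\text{for }v\notin\Sigma,\qquad\text{where }\tau_vc(t)=c(t-\log q_v).
\end{equation}

By \cite{CS}, the Jacquet integral is a regular function of the unramified character. So for every module $E$ over $\C[T_0(k_v)/T_0(\mathcal O_v)]$, it defines an $E$-valued Whittaker functional on $\Ind_{B_0(k_v)}^{G(k_v)}E$. On the spherical vector with value $c\in E$ at the identity, this functional equals
\[
\prod_{\alpha>0}\bigl(1-q_v^{-1}\alpha^\vee(\mathfrak p_v)\bigr)c,
\]
where $\mathfrak p_v$ is a uniformiser. Embed $\Pi_v$ in an unramified principal series of $L(k_v)$. Then $\sum_j c_j(t)\phi_j$ becomes such a spherical vector. The module $E$ is a sum of copies of $C^\infty(\R)$, on which $T_0(k_v)$ acts by translations twisted by the inducing character. The roots of $L$ contribute a scalar, which is nonzero because $\Pi_v$ is generic. The other roots contribute $p_v(\tau_v)$. Since the functional must vanish, we get \eqref{diff}.

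\emph{Step 2: there are finitely many exponents.} Fix $v\notin\Sigma$. By \eqref{diff}, $c_j$ is a finite sum of terms $e^{st}t^lc(t)$, with $c$ smooth of period $\log q_v$. Expanding each $c$ in a Fourier series gives
\[
c_j(t)=\sum_se^{st}P_s(t),
\]
where the $P_s$ are polynomials of bounded degree and $s$ runs over the zeros of $p_v(q_v^{-s})$. This expansion is unique and commutes with translations. So if $P_s\neq0$, then $p_{v'}(q_{v'}^{-s})=0$ for every $v'\notin\Sigma$. If $v$ and $v'$ have different residue characteristics, then $\log q_v/\log q_{v'}$ is irrational, and the two equations have only finitely many common solutions. Thus $c_j$ is an exponential polynomial.

\emph{Step 3: the exponents are negative.} Let $s_1$ be an exponent, so that $p_v(q_v^{-s_1})=0$ for all $v\notin\Sigma$. If one of these $\Pi_v$ is tempered, then $\Re s_1=-1/i$ for some $i\geq1$. Now let $\Pi$ be globally generic, and suppose that $\Re s_1\geq0$. By (E1) and (E3), the function $\prod_iL^{\Sigma'}(1+is,\Pi,r_i)^{-1}$ has at most a simple pole at $s_1$, for every finite $\Sigma'\supset\Sigma$. Multiplying by the $p_v(q_v^{-s})$ with $v\in\Sigma'\setminus\Sigma$, we see that $\prod_iL^\Sigma(1+is,\Pi,r_i)^{-1}$ vanishes at $s_1$ to arbitrarily high order. This is impossible. So $\Re s_1<0$ in both cases.

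By Step 2, an ideal of finite codimension in the centre of the enveloping algebra kills all cuspidal components of $F_\chi$. It therefore kills $F_\chi$ \cite[I.3.4]{MW}, and $F_\chi$ is an automorphic form. By Step 3 and Langlands' criterion \cite[I.4.11]{MW}, it is square integrable. By (E1) it is a sum of residues. Hence the $\Pi$-part of its constant term has the form $\sum_{s\in\mathcal X}e^{-st}\phi_s$, and for $\phi=b(t)\phi_0$ we get
\[
\langle\mathcal E_{a(\partial)\phi},F\rangle=\sum_{s\in\mathcal X}a(s)\,\langle\phi_0,\phi_s\rangle\int_\R b(t)e^{-st}\,dt=0 .
\]
Letting $\Psi*\mathcal E_{a(\partial)\phi}$ tend to $\mathcal E_{a(\partial)\phi}$ proves the proposition.
\end{proof}

\section{The period of a pseudo-Eisenstein series and its unfolding}\label{s:unfold}
In this section, we prove Theorem~\ref{pole} by isolating one term in the identity of Proposition~\ref{spectral}. Fix $\phi=b(t)\phi_0$, and put $\phi'=a(\partial)\phi$. The preimage of $P$ in $R$ is $R_P=R^+R^\lambda$, where $R^+=H^+U^+$ is the unipotent group with Lie algebra $\mathfrak r^+$. Let $\delta_{R_P}$ be its modulus character.

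\subsection{Separation of orbits}
Let $\beta$ be a smooth $K$-finite function on the compact space $P(\A)\backslash G(\A)$. Multiplication by $\beta$ preserves $\mathcal V$ and commutes with $\partial$. So Proposition~\ref{spectral} gives
\[
\int_{[R]}\sum_{\gamma\in P(k)\backslash G(k)}\beta(\gamma r)\phi'(\gamma r)\Theta^\Phi(r)\,dr=0 .
\]
By absolute convergence, the left side is the integral of $\beta$ against a finite complex measure. Such $\beta$ are uniformly dense in the continuous functions, so the measure is zero.

We restrict it to the Borel set $P(\A)\backslash P(\A)R(\A)$. A rational point $\gamma$ in this set is a rational point of $R_P\backslash R$. This variety is fibred over a flag variety of $H$ with fibre $(U\cap P)\backslash U$, so $R(k)$ is transitive on its rational points. Hence only the orbit $P(k)R(k)$ contributes. After unfolding, the restricted measure is given on $R_P(\A)\backslash R(\A)$ by the density
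\[
r\longmapsto\int_{[R^\lambda]}\phi'(r_0r)\,\delta_{R_P}^{-1}(r_0)\int_{[R^+]}\Theta^\Phi(nr_0r)\,dn\,dr_0 .
\]
The function $\phi'(r_0r)$ is rapidly decreasing on $[R^\lambda]$, and the theta series has moderate growth, even when its terms are replaced by their absolute values. So the density is continuous, and it vanishes everywhere. At $r=1$ we get
\begin{equation}\label{orbit}
\int_{[R^\lambda]}\phi'(r_0)\,\delta_{R_P}^{-1}(r_0)\int_{[R^+]}\Theta^\Phi(nr_0)\,dn\,dr_0=0\qquad\text{for all }\Phi .
\end{equation}

\subsection{Separation of the terms of the theta series}
We realise $\omega$ on Schwartz functions on $\W^-(\A)$ with values in the Weil representation $\omega_0$ of $\W^\lambda$. If $\Theta_0$ is the theta functional on $\omega_0$, then
\[
\Theta^\Phi(r)=\sum_{x\in\W^-(k)}\Theta_0\bigl((\omega(r)\Phi)(x)\bigr),\qquad \W^-=S^-\oplus\g_1^- .
\]
The action of $R_P$ on this model covers an affine action on $\W^-\cong\W/(\W^\lambda\oplus\W^+)$. On the coordinate in $S^-$ this action is linear.

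Fix a finite place $v$, and multiply $\Phi$ by the characteristic function of a lattice in $S^-(k_v)$. Let the lattice shrink to $0$. By dominated convergence, \eqref{orbit} remains true when the sum is restricted to $x\in\g_1^-(k)$. The group $U^+$ acts on the term of index $x$ through its quotient $\g_1^+$, by the character $\psi(\langle x,\cdot\rangle)$. So the integral over $[U^+]$ leaves only $x=0$. For this term,
\[
(\omega(nr_0)\Phi)(0)=|\det(r_0|\W^+)|^{1/2}\,\omega_0(r_0)\bigl(\Phi(0)\bigr).
\]
The torus $T$ acts linearly in $\omega_0$. Hence $\lambda(\Gm)$ acts trivially, and $\omega_0$ is the Weil representation of $\D^\lambda$ with its standard splitting.

Put $\varphi_0=\delta_P^{-1/2}\phi_0|_{L(\A)}\in\Pi$ and $\nu=\delta_P^{1/2}\delta_{R_P}^{-1}|\det(\cdot|\W^+)|^{1/2}$. We have shown that
\begin{equation}\label{last}
\int_{[R^\lambda]}\bigl(a(d/dt)b\bigr)(t(r_0))\,\nu(r_0)\,\varphi_0(r_0)\,\Theta_0^{\Phi(0)}(r_0)\,dr_0=0 .
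\end{equation}

\subsection{Proof of Theorem~\ref{pole}}
Since $\g_{-i}\cong\g_i$ as $H$-modules, we have $d(\g)=d(\g_0)+2d(\g_{\geq1})$. Therefore $\nu(\lambda(z))$ is $|z|$ raised to the power
\[
\tfrac12d(\g)-d(\h)-d(\g_{\geq1})+\tfrac12d(\W)=\tfrac12\bigl(d(V_\D)-d(\h)\bigr)=-s_0\langle\varpi,\lambda\rangle .
\]
As $H^\lambda/\lambda(\Gm)$ is semisimple, it follows that $\nu=e^{-s_0t}$ on $R^\lambda(\A)$. Integrating \eqref{last} first over $[\lambda(\Gm)]$ gives
\[
a(s_0)\cdot\int_\R b(t)e^{-s_0t}\,dt\cdot\Per_{\D^\lambda}(\varphi_0,\Phi(0))=0 .
\]
The function $b$, the $K$-finite vector $\varphi_0\in\Pi$ and the vector $\Phi(0)\in\omega_0$ are arbitrary. If $\Per_{\D^\lambda}$ does not vanish on $\Pi$, then $a(s_0)=0$. So $s_0\in\mathcal X$, which proves the theorem.\qed

\section{Transfer of periods by the theta correspondence}\label{s:lift}
In this section, we move the periods of rows 2--5 to even orthogonal groups, which do occur as Levi subgroups of the groups we need.

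\subsection{Theta lifts for similitude groups}
Let $W$ be a symplectic space of dimension $2n$, and let $V$ be a split quadratic space of dimension $2l$. The group
\[
\mathcal G=\{(g,h)\in\GSp(W)\times\GSO(V)\text{ with equal similitudes}\}/\Gm
\]
acts on the symplectic space $\Hom(W,V)$. Its standard splitting gives the usual unitary Weil representation for similitudes \cite{Ro}. For a cusp form $\xi$ on $\PGSO(V)$, put
\[
\theta(\xi,\Phi)(g)=\int_{[\SO(V)]}\Theta^\Phi(g,h_1h)\xi(h_1h)\,dh_1,\qquad(g,h)\in\mathcal G(\A).
\]
Let $\theta'$ be the adjoint lift from $\PGSp(W)$. We use the following facts.
\begin{enumerate}
\item[(T1)] Let $\pi_0$ be an irreducible space of cusp forms on $\Sp(W)$. Let $l$ be its first occurrence, that is, the least $l$ for which its lift to $\mathrm O(V)$ is nonzero. Then this lift is cuspidal \cite{Ra}, and lifting it back gives the space $\pi_0$ \cite{Moe}.
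\item[(T2)] If $\pi_0$ is globally generic, then $l=n$ when $L^\Sigma(s,\pi_0,\std)$ has a pole at $s=1$, and $l=n+1$ otherwise \cite{GRS}. In the second case $L^\Sigma(1,\pi_0,\std)\neq0$ \cite{Sh}.
\item[(T3)] For $l\in\{n,n+1\}$, a nonzero local lift of a tempered representation is tempered \cite{GI,Pa,AB}.
\item[(T4)] For $l=n+1$, the local similitude lift of an unramified representation is unramified. Its Satake parameter is obtained from $\Spin_{2n+1}\subset\Spin_{2n+2}$ \cite{CG}.
\end{enumerate}

Let $\pi_1$ be a tempered representation in the generic spectrum of $\PGSp(W)$, and let $l$ be given by (T2). We say that an irreducible cuspidal representation of $\PGSO(V)$ is \emph{related} to $\pi_1$ if it is tempered and has almost everywhere the same Satake parameter as $\pi_1$. The parameters are compared through $\Spin_{2n}\subset\Spin_{2n+1}\subset\Spin_{2n+2}$.

\begin{lem}\label{lift}
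The space $\theta'(\pi_1)$ is cuspidal, and its irreducible constituents are related to $\pi_1$. Every $K$-finite vector of $\pi_1$ is a finite sum of forms $\theta(\xi,\Phi)$, with each $\xi$ in a representation related to $\pi_1$.
\end{lem}
\begin{proof}
Isomorphic spaces $\pi_0$ have the same first occurrence. Otherwise the graph of an isomorphism would have the same first lift as one of them, contrary to (T1). So the spaces with first occurrence $l$ span a sum of isotypic components. It is stable under conjugation by $\GSp(W)(k)$, because $V$ is split.

Apply the orthogonal projection onto this sum along each coset of $\Sp(W)(\A)$. This gives an equivariant orthogonal projection on the cusp forms of $\PGSp(W)$. Let $\mathcal C$ be its image. Isotypic projections preserve subrepresentations, so this projection preserves the forms with zero Whittaker function. It therefore preserves the generic spectrum, and acts on $\pi_1$ by $0$ or $1$. The restriction of $\pi_1$ to $\Sp(W)(\A)$ has a globally generic constituent. Hence $\pi_1\subset\mathcal C$ by (T2).

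Let $\mathcal C[\pi_1]$ be the $\pi_1$-isotypic part of $\mathcal C$, and let $\mathcal B$ be its lift to $\mathrm{GO}(V)$. By (T1), $\mathcal B$ is cuspidal, and its lift back is a subrepresentation of $\mathcal C$. No nonzero vector of $\mathcal C[\pi_1]$ has all its lifts equal to zero. By adjointness, no such vector is orthogonal to the lift of $\mathcal B$. So the lift of $\mathcal B$ contains the $K$-finite vectors of $\mathcal C[\pi_1]$. A theta integral over $[\mathrm O(V)]$ is a finite sum of theta integrals over $[\SO(V)]$. It remains to show that each irreducible constituent $\Pi$ of $\mathcal B$ on $\PGSO(V)$ is related to $\pi_1$.

At every place, $\Pi_v$ corresponds to $\pi_{1,v}$. So $\Pi$ is tempered by (T3), and for $l=n+1$ we conclude by (T4). For $l=n$, add a hyperbolic plane to $V$ and evaluate at $0$ in the resulting mixed model. Since the splittings are standard, this map is equivariant up to a positive character $\nu_v$ of the Levi subgroup. So the lift of $\pi_{1,v}$ to $\PGSO_{2n+2}$ is a subquotient of $\Ind(\Pi_v\otimes\nu_v)$. By (T4), we have $c(\pi_{1,v})=c(\Pi_v)c(\nu_v)$ for almost all $v$. Both representations are tempered, so $c(\nu_v)=1$.
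\end{proof}

\subsection{Unfolding process}\label{s:transfer}
In row 2 with $m=1$ and in rows 3--5, we have $W=(A\otimes\mathrm{Sym}^{2j})\oplus B$ as an $\SL_2$-module, with $A$ and $B$ symplectic. For $n=3,4,5,6$ respectively,
\[
(\dim A,\dim B,j)=(2,0,1),\quad(2,2,1),\quad(2,0,2),\quad(4,0,1).
\]
The group $H$ consists of the pairs in $\GSp(A)\times\GSp(B)$ with equal similitudes, modulo $\Gm$; the second factor is omitted if $B=0$. We have $G=\PGSp(W)\times G^\flat$. Here $G^\flat$ is the quotient $\PGSp(A)$ of $H$ if $n=3$, the quotient $\PGSp(B)$ if $n=4$, and trivial otherwise.

Write $V=(A\otimes\mathrm{Sym}^{2j-1})\oplus V_0$, and assume $\dim V_0\geq4$. This defines $\iota':\SL_2\to\SO(V)$. By Witt's theorem, the nilpotent elements of this Jordan type form one $\SO(V)(k)$-orbit. Let $H'$ be the group of triples in $\GSp(A)\times\GSp(B)\times\GSO(V_0)$ with equal similitudes, modulo $\Gm$. It is semisimple. Put
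\[
\D'=\bigl(\PGSO(V)\times G^\flat,\ H',\ B\otimes V_0,\ \iota'\bigr),
\]
and let $R'=H'\ltimes U'$ be the associated group.

\begin{prop}\label{transfer}
Let $\Pi_1$ and $\pi^\flat$ be cuspidal representations of $\PGSO(V)$ and $G^\flat$. If $\Per_\D(\theta(\xi,\Phi)\otimes\varphi^\flat)$ is formed with $\xi\in\Pi_1$ and $\varphi^\flat\in\pi^\flat$ by integrating first over $[U]$, then the integral over $[H]$ converges absolutely. It is zero if $\Per_{\D'}$ vanishes on $\Pi_1\otimes\pi^\flat$.
\end{prop}
\begin{proof}
Let $W_i$ be the weight spaces of $\iota$, and put $X=\bigoplus_{i>0}W_i$. Then $W_0=A\oplus B$ and $U=U_XN_X$, where $U_X\subset\GL(X)$ and $N_X$ is the unipotent radical of the stabiliser of $X$. Let $f_0:X\to W_0$ be equal to $f$ on $W_2$ and to zero on $W_4$. Its image is $A$.

In the mixed model, $\Theta^\Phi$ is a sum over $x\in\Hom(X,V)(k)$ of theta series for $\Hom(W_0,V)$. We integrate it against $\psi_U$ in three steps.
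\begin{enumerate}
\item[(1)] The character $\psi_U$ is trivial on the centre of $N_X$. So only the $x$ with isotropic image $Y_x$ contribute.
\item[(2)] For such $x$, use the mixed model of $\Hom(W_0,V)$ attached to $Y_x$. This gives a further sum over $y\in\Hom(Y_x,W_0)(k)$. The quotient $\Hom(W_0,X)$ of $N_X$ acts on the term $(x,y)$ by the character dual to $yx$. So $yx=cf_0$, for a fixed $c\in k^\times$. Thus $x$ determines $y$, and $\ker x\subset W_4$.
\item[(3)] If $\ker x\neq0$, then the subgroup $\Hom(W_2,\ker x)$ of $U_X$ acts trivially on the term $(x,y)$, while $\psi_U$ is nontrivial on it. So only injective $x$ contribute.
\end{enumerate}

The remaining $x$ form one $\SO(V)(k)$-orbit. Take a representative $x_0$ with image $Y$, and let $y_0$ be the corresponding $y$. Write $V=Y\oplus V_0\oplus Y^*$. The stabiliser of $x_0$ is $\SO(V_0)N_Y$, where $N_Y$ is the unipotent radical of the stabiliser of $Y$. Give $x_0(W_{2i})$ the weight $2i-1$. Then the stabiliser of $x_0$ in the preimage of $HU_X$ in $\mathcal G$ is $R'$, with $U'=(x_0U_Xx_0^{-1})N_Y$.

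The value $\Phi(x_0,y_0)$ lies in the Weil representation of
\[
\Hom(W_0,V_0)=(A\otimes V_0)\oplus(B\otimes V_0).
\]
The group $N_Y$ acts on it through the Heisenberg group of $A\otimes V_0$. Indeed, $\Hom(V_0,Y)$ maps to that group by composition with $y_0$, and the centre $\wedge^2Y$ acts by the character attached to the pullback under $y_0$ of the form on $A$. Together with the character $\psi_U$ of $U_X$, this is the action of $U'$ attached to a nilpotent element of the type of $\iota'$. A maximal torus of $H'$ fixes $(x_0,y_0)$ and acts linearly, so the splitting over $H'$ is standard. Unfolding now gives
\begin{equation}\label{unf}
\Per_\D(\theta(\xi,\Phi)\otimes\varphi^\flat)=\int_{(\SO(V_0)N_Y)(\A)\backslash\SO(V)(\A)}\Per_{\D'}\bigl(\Pi_1(h)\xi\otimes\varphi^\flat,\ (\omega(h)\Phi)(x_0,y_0)\bigr)\,dh,
\end{equation}
provided that the double integral on the right converges absolutely.

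To check this, write $h=u^{-1}h_1$, with $u\in\GL(Y)(\A)$ and $h_1$ in a maximal compact subgroup. At $r'\in[R']$, the theta series and the modulus character are together bounded by $\|r'\|^{C_1}|\det u|^{C_2}\Phi_1(u)$. Here $\|\cdot\|$ denotes a height, and $\Phi_1\geq0$ is a Schwartz function on $\mathrm{End}(Y)(\A)$. The rapid decrease of $\xi$ gives two bounds,
\[
|\xi(r'h)|\ll\|r'\|^{-C_3}\|u\|^{C_4}\qquad\text{and}\qquad|\xi(r'h)|\ll|\det u|^{C_5},
\]
where $C_3,C_5\geq0$ are arbitrary and $C_4$ depends only on $C_3$. The second holds because $r'h$ goes into the cusp defined by $Y$ as $|\det u|\to0$, uniformly in $r'$. Take the geometric mean of the two bounds, and recall that $\varphi^\flat$ is bounded. For large $C_3$ the integral over $[R']$ converges. What remains is the Godement--Jacquet majorant
\[
\int_{\GL(Y)(\A)}\Phi_1(u)\,\|u\|^{C_4/2}\,|\det u|^{C_2+C_5/2}\,du,
\]
which converges for large $C_5$. This proves \eqref{unf}, and with it the proposition.
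\end{proof}

\section{Central $L$-values}\label{s:central}
In this section, we apply Theorem~\ref{pole} to the quadruples of Appendix~\ref{app}.

\subsection{From poles to central values}
\begin{prop}\label{value}
Let $(\D,\lambda)$ be a line of Table~\ref{T2}. Let $\Pi$ be a tempered cuspidal representation of $L/\lambda(\Gm)$ such that $L^\Sigma(s,\Pi,r_2)$ has a simple pole at $s=1$. If $\Per_{\D^\lambda}$ does not vanish on $\Pi$, then $L^\Sigma(s,\Pi,r_1)$ is holomorphic and nonzero at $s=1/2$.
\end{prop}
\begin{proof}
By Lemma~\ref{tables}, $\D$ is irregular and $s_0=1/2$. By Theorem~\ref{pole} and (E1), $M(s)$ has a pole of order exactly one at $s=1/2$. Since $\Pi$ is tempered, the operators $M_v(s)$ and the denominators in \eqref{M} are holomorphic and nonzero for $\Re s>0$. So $L^\Sigma(s,\Pi,r_1)L^\Sigma(2s,\Pi,r_2)$ has a simple pole at $s=1/2$. The second factor accounts for this pole.
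\end{proof}

The condition on $r_2$ is automatic except in lines (f) and (g), since $r_2$ is trivial in the other lines.

\subsection{Proof of Theorem~\ref{main}}\label{s:proof}
We go through Table~\ref{T1}.

\emph{Rows 6, 7 and 8.} These quadruples are the fixed-point quadruples of lines (a), (b) and (c). So Proposition~\ref{value} applies to $\pi$.

\emph{Rows 3, 4, 5, and row 2 with $m=1$.} Write $\pi=\pi_1\otimes\pi^\flat$. By (T2) and our hypothesis, either $l=n+1$, or $l=n\in\{4,6\}$. In each case $\dim V_0\geq4$. By Lemma~\ref{lift} and Proposition~\ref{transfer}, the period $\Per_{\D'}$ is nonzero on $\Pi=\Pi_1\otimes\pi^\flat$ for some $\Pi_1$ related to $\pi_1$. By Lemma~\ref{tables}, $\D'$ is the fixed-point quadruple of the following line:
\[
\begin{array}{c|cccccc}
(n,l)&(3,4)&(4,5)&(5,6)&(6,7)&(4,4)&(6,6)\\\hline
\text{line}&\text{(h)}&\text{(g)}&\text{(d)}&\text{(f)}&\text{(i)}&\text{(e)}
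\end{array}
\]

Suppose that $l=n+1$. Each half-spin representation of $\Spin_{2n+2}$ restricts to the spin representation of $\Spin_{2n+1}$, so $L^\Sigma(s,\Pi,r_1)=L^\Sigma(s,\pi,\rho)$. In lines (f) and (g),
\[
L^\Sigma(s,\Pi,r_2)=\zeta_k^\Sigma(s)\,L^\Sigma(s,\pi_1,\std),
\]
and this has a simple pole at $s=1$ by (T2). We conclude by Proposition~\ref{value}.

Suppose that $l=n$. Then $L^\Sigma(s,\pi,\rho)=L^\Sigma(s,\Pi,r_1)L^\Sigma(s,\Pi^\sigma,r_1)$, where $\sigma$ is conjugation by a reflection in $\mathrm O(V_0)(k)$. This automorphism preserves $\D'$ and its standard splitting. So Proposition~\ref{value} applies to both factors.

\emph{Row 1.} Tempered cuspidal representations have generic Arthur parameters. For such parameters, \cite[Theorem 5.7]{JZ} states that a nonzero Bessel period forces the complete tensor product $L$-function to be holomorphic and nonzero at $1/2$. By temperedness the local factors are finite there, so the same holds for $L^\Sigma$.

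\emph{Row 2 with $m\geq2$.} Take $\dim W=6$ and $\dim V=8$, and write $\pi=\pi_1\otimes\pi_2$. Let $\jmath:\SO_8\to\PGSO(V)$ be the natural isogeny followed by triality, so that its dual is a half-spin representation. By Lemma~\ref{lift}, the pullback of $\theta'(\pi_1)$ by $\jmath$ is a sum of tempered cuspidal representations of $\SO_8$. Their standard Satake parameters are $\Spin(c(\pi_{1,v}))$. By row 1, it suffices to show that the Bessel period is nonzero on $\jmath^*\theta'(\pi_1)\otimes\pi_2$.

For $m\geq3$, the group $H$ is the fibre product of $\mathcal G$ and $\SO_{\min(8,2m+1)}$ over $\PGSO(V)$, and $S=\Hom(W,V)$. It is an extension of $\SO_{\min(8,2m+1)}$ by $\Sp(W)$. Integrating first over $[\Sp(W)]$ identifies $\Per_\D$ with this Bessel period. Replacing $\psi$ by $\bar\psi$ is harmless here, because $V$ is split.

For $m=2$, write $W=A\oplus B$ with $\dim A=4$. Then $H$ is the stabiliser of this decomposition in $\PGSp(W)$, and it maps onto $\SO_5=\PGSp(A)$. Under $\jmath$, the Bessel subgroup becomes $\PGSp(A)\ltimes\wedge^2A$, where $\wedge^2A$ is a Siegel unipotent radical and the character is given by the form on $A$. We use the Schr\"odinger model on $\Hom(A,W)$. The integral over $[\wedge^2A]$ leaves the isometric embeddings, and these form one closed $\Sp(W)$-orbit with stabiliser $\Sp(B)$. If $x_0$ is the inclusion of $A$, the Bessel period of $\jmath^*\theta'(\varphi_1,\Phi)\otimes\varphi_2$ is therefore
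\[
\int_{\Sp(B)(\A)\backslash\Sp(W)(\A)}\overline{\Phi(g^{-1}x_0)}\;\Per_\D(\pi_1(g)\varphi_1\otimes\varphi_2)\,dg .
\]
This converges absolutely, because cusp forms are bounded. Since the orbit is closed and the period is continuous in $g$, it can vanish for all $\Phi$ only if $\Per_\D(\varphi_1\otimes\varphi_2)=0$. This completes the proof.\qed

\appendix
\section{The irregular quadruples}\label{app}
In this appendix, we list the pairs $(\D,\lambda)$ used in Section~\ref{s:central}. In Table~\ref{T2}, $G$ is split and adjoint, and $H$ is the connected subgroup of $G\times\Sp(S)$ with the indicated Lie algebra. Representations are denoted by their dimensions, and trivial summands of $V_\D$ are omitted.

We take $L$ as in Table~\ref{T3}, we let $\lambda$ be its fundamental coweight, and we take $\iota$ principal in a standard Levi subgroup of $L$. As $G$ is adjoint, $L/\lambda(\Gm)=L^{\rm ad}$. In line (h), $\mathfrak{so}_7$ is embedded by its spin representation in the factor $\mathfrak{so}_8$ of the centraliser of $\iota$. In all other lines, $\h$ is the full centraliser.

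\begin{table}[h]
\caption{Irregular quadruples.}\label{T2}
\small
\begin{tabular}{lllllllccc}\hline
&$G$&$\h$&$S$&$\iota$&$V_\D$&$\lambda$&$d(\h)$&$d(V_\D)$&$\langle\varpi,\lambda\rangle$\\\hline
(a)&$E_6$&$G_2$&$0$&$2A_2$&$7+7$&$\alpha_{\rm long}^\vee$&6&4&2\\
(b)&$E_7$&$G_2$&$0$&$A_5''$&$7+7$&$\alpha_{\rm long}^\vee$&6&4&2\\
(c)&$E_8$&$G_2$&$0$&$E_6$&$7+7$&$\alpha_{\rm long}^\vee$&6&4&2\\
(d)&$E_7$&$B_3A_1$&$0$&$A_3$&$7+8\otimes2$&$(1^2,0)$&8&6&2\\
(e)&$E_7$&$B_4A_1$&$0$&$2A_1$&$9+16\otimes2$&$(1^2,0^2)$&12&10&2\\
(f)&$E_8$&$B_6$&$0$&$2A_1$&$13+64$&$(1^4,0^2)$&32&28&4\\
(g)&$E_7$&$D_6$&$32'$&$A_1$&$32+32'$&$(1^4,0^2)$&28&24&4\\
(h)&$D_6$&$B_3A_1$&$0$&$A_1$&$7+8\otimes2$&$(1^2,0)$&8&6&2\\
(i)&$D_6$&$D_4A_1$&$8_s\otimes2$&$A_1$&$(8_v+8_s)\otimes2$&$(1^2,0^2)$&10&8&2\\\hline
\end{tabular}
\end{table}

\begin{table}[h]
\caption{Their Levi subgroups and $L$-functions.}\label{T3}
\small
\begin{tabular}{llllll}\hline
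&$L^{\rm ad}$&$\iota$&$H^\lambda/\lambda(\Gm)$&$r_1$&$r_2$\\\hline
(a)&$\PGL_6$&$[3^2]$&$A_1$&$\wedge^3$&$1$\\
(b)&$\PGSO_{12}$&$[6^2]$&$A_1$&$\HSpin$&$1$\\
(c)&$E_7^{\rm ad}$&$E_6$&$A_1$&$56$&$1$\\
(d)&$\PGSO_{12}$&$[4^2,1^4]$&$A_1^3$&$\HSpin$&$1$\\
(e)&$\PGSO_{12}$&$[2^4,1^4]$&$B_2A_1^2$&$\HSpin$&$1$\\
(f)&$\PGSO_{14}$&$[2^4,1^6]$&$B_2A_3$&$\HSpin$&$\std_{14}$\\
(g)&$\PGSO_{10}\times\PGL_2$&$([2^2,1^6],1)$&$A_3A_1^2$&$\HSpin\otimes\std$&$\std_{10}$\\
(h)&$\PGSO_8\times\PGL_2$&$([2^2,1^4],1)$&$A_1^3$&$\HSpin\otimes\std$&$1$\\
(i)&$\PGSO_8\times\PGL_2$&$([2^2,1^4],1)$&$A_1^4$&$\HSpin\otimes\std$&$1$\\\hline
\end{tabular}
\end{table}

\begin{lem}\label{tables}
In every line, $\D$ is irregular and $s_0=1/2$. The fixed-point quadruples are those stated in \S\ref{s:proof}.
\end{lem}
\begin{proof}
\emph{The entries of the tables.} The centralisers and weighted Dynkin diagrams are listed in \cite[\S13.1]{Ca}. They give
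\[
\begin{array}{c|cccccc}
\text{line}&\text{(a)--(c)}&\text{(d)}&\text{(e)}&\text{(f)}&\text{(g)}&\text{(h), (i)}\\\hline
{[\g_0,\g_0]}&D_4&D_4A_1&D_5A_1&D_7&D_6&D_4A_1\\
\g_1&0&8\otimes2&16\otimes2&64&32&8_v\otimes2
\end{array}
\]
and hence $V_\D$. The cocharacter $\lambda$ commutes with $\iota$, and its weights on $\g$ lie in $\{0,\pm1,\pm2\}$. Together with the type of $Z_L(\iota)$, this determines it as a cocharacter of $Z_G(\iota)$. In line (h), we choose $\mathfrak{so}_7$ so that $\lambda$ is the coroot of one of its long roots. In every line $\lambda$ lies in the coroot lattice of $\h$, so it lifts to $H$.

The numbers $d$ are read off from the weights. For instance, in line (f) the multiplicities of the weights $1$ and $2$ are $(20,6)$ on $\h$, $(4,0)$ on $13$, and $(16,4)$ on $64$. So $d(\h)=32$ and $d(V_\D)=4+24$. In all lines $d(\h)-d(V_\D)=\langle\varpi,\lambda\rangle$, which means $s_0=1/2$.

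\emph{Irregularity.} We compute stabilisers one summand at a time, and apply Lemma~\ref{criterion}.
\begin{itemize}
\item In (a)--(c), two generic vectors of $7$ are fixed by an $\mathfrak{sl}_2$.
\item In (d) and (h), a generic vector of $7$ is fixed by $\mathfrak{sl}_4$. In (i), so are two generic vectors of $8_v$. Line (e) reduces to (i), up to triality, after fixing a generic vector of $9$. In each case there remain two copies of $4+4^*$, where a generic point is fixed by an $\mathfrak{sl}_2$.
\item Line (f) reduces to (g) after fixing a generic vector of $13$. A generic vector of $32$ is fixed by $\mathfrak{sl}_6$ \cite{Ig}, which acts on $32'$ as $6+\wedge^36+6^*$. A generic vector of $\wedge^36$ is fixed by $\mathfrak{sl}_3\times\mathfrak{sl}_3$. In this algebra, a generic point of $6+6^*$ is fixed by $\mathfrak{sl}_2\times\mathfrak{sl}_2$.
\end{itemize}

\emph{The fixed-point quadruples.} In lines (a)--(f) we have $\D^\lambda=(L^{\rm ad},Z_{L^{\rm ad}}(\iota)^\circ,0,\iota)$, as required. In (b), with Bourbaki's numbering, $A_5''$ has the nodes $2,4,5,6,7$ and $r_1$ is attached to node $3$. This agrees with our convention for row 7.

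In lines (g)--(i), both $H^\lambda/\lambda(\Gm)$ and $H'$ are connected subgroups of $L^{\rm ad}\times\Sp(S^\lambda)$, so it is enough to compare Lie algebras. A rescaling of the form on $B\otimes V_0$ is absorbed by conjugation by $\PGL_2(k)$.

In (g), we have $32^\lambda=6\otimes2_a$ and $(32')^\lambda=6\otimes2_b$, where $a$ and $b$ label the two factors $A_1$. The factor $a$ acts nontrivially on $\g_1^\lambda$, so it lies in $\mathfrak{so}_{10}$. Hence $b$ is the factor $\PGL_2$, and $S^\lambda=B\otimes V_0$.

In (h) and (i), take $\iota$ to be the highest root $\SL_2$ of the factor $D_4$ of $L$. Its centraliser in that factor is the product of the three $A_1$ at the outer nodes $a,b,c$. We label them so that $r_1$ is attached to $a$; then $a$ is the factor $A_1$ of $\h$. Let $2'$ be the standard representation of the remaining factor $A_1$ of $L$. In (h), $\h^\lambda$ contains $a$, one further factor $c$, and the diagonal of $b$ with the remaining factor. In (i), $S^\lambda=2_a\otimes2_c\otimes2'$, after exchanging $b$ and $c$ if necessary. In both cases we identify the $D_4$ factor with $\PGSO(V)$ so that $b$ is the node of $V$. Then $\D^\lambda=\D'$, and $r_1$ is $\HSpin\otimes\std$.
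\end{proof}

\begin{thebibliography}{BZSV}
\bibitem[AB]{AB} J. Adams and D. Barbasch, \emph{Reductive dual pair correspondence for complex groups}, J. Funct. Anal. 132 (1995).
\bibitem[AGR]{AGR} A. Ash, D. Ginzburg and S. Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. 296 (1993).
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{Comparison of local relative characters and the Ichino--Ikeda conjecture for unitary groups}, J. Inst. Math. Jussieu 20 (2021).
\bibitem[BCZ]{BCZ} R. Beuzart-Plessis, P.-H. Chaudouard and M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).
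\bibitem[Ca]{Ca} R. W. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem[CS]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).
\bibitem[CG]{CG} G. Chenevier and W. T. Gan, \emph{Triality and functoriality}, arXiv:2510.21169.
\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).
\bibitem[GW]{GW} W. T. Gan and B. Wang Peng Jun, \emph{Generalised Whittaker models as instances of relative Langlands duality}, Adv. Math. 463 (2025).
\bibitem[GJR]{GJR} D. Ginzburg, D. Jiang and S. Rallis, \emph{On the nonvanishing of the central value of the Rankin--Selberg $L$-functions}, J. Amer. Math. Soc. 17 (2004).
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{Periods, poles of $L$-functions and symplectic-orthogonal theta lifts}, J. reine angew. Math. 487 (1997).
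\bibitem[GZ]{GZ} R. Gomez and C.-B. Zhu, \emph{Local theta lifting of generalized Whittaker models associated to nilpotent orbits}, Geom. Funct. Anal. 24 (2014).
\bibitem[GS]{GS} D. Gourevitch and E. Sayag, \emph{Annihilator varieties of distinguished modules of reductive Lie algebras}, Forum Math. Sigma 9 (2021).
\bibitem[Ig]{Ig} J. Igusa, \emph{A classification of spinors up to dimension twelve}, Amer. J. Math. 92 (1970).
\bibitem[JR]{JR} H. Jacquet and S. Rallis, \emph{Symplectic periods}, J. reine angew. Math. 423 (1992).
\bibitem[Ji]{Ji} D. Jiang, \emph{$G_2$-periods and residual representations}, J. reine angew. Math. 497 (1998).
\bibitem[JZ]{JZ} D. Jiang and L. Zhang, \emph{Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191 (2020).
\bibitem[Kn]{Kn} F. Knop, \emph{Classification of multiplicity free symplectic representations}, J. Algebra 301 (2006).
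\bibitem[Ko]{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
\bibitem[Loh]{Loh} C. J. S. Loh, \emph{Period integrals of distinguished polarised strongly tempered hyperspherical varieties}, arXiv:2603.23895.
\bibitem[MWZ]{MWZ} Z. Mao, C. Wan and L. Zhang, \emph{Strongly tempered hyperspherical Hamiltonian spaces}, arXiv:2405.17699.
\bibitem[Moe]{Moe} C. M{\oe}glin, \emph{Non nullit\'e de certains rel\`evements par s\'eries th\^eta}, J. Lie Theory 7 (1997).
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Moo]{Moo} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).
\bibitem[Pa]{Pa} A. Paul, \emph{On the Howe correspondence for symplectic-orthogonal groups}, J. Funct. Anal. 228 (2005).
\bibitem[PWZ1]{PWZ1} A. Pollack, C. Wan and M. Zydor, \emph{A $G_2$-period of a Fourier coefficient of an Eisenstein series on $E_6$}, Israel J. Math. 234 (2019).
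\bibitem[PWZ2]{PWZ2} A. Pollack, C. Wan and M. Zydor, \emph{On the residue method for period integrals}, Duke Math. J. 170 (2021).
\bibitem[Ra]{Ra} S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. 51 (1984).
\bibitem[Ro]{Ro} B. Roberts, \emph{The theta correspondence for similitudes}, Israel J. Math. 94 (1996).
\bibitem[Sh]{Sh} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc., 2010.
\bibitem[WZ]{WZ} C. Wan and L. Zhang, \emph{Periods of automorphic forms associated to strongly tempered spherical varieties}, arXiv:2102.03695.
\end{thebibliography}
\end{document}
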